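\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb,hyperref}

\def\C{{\mathbf C}}
\def\R{{\mathbf R}}
\def\Z{{\mathbf Z}}
\def\Q{{\mathbf Q}}
\def\A{{\mathbf A}}
\def\g{{\mathfrak g}}
\def\k{{\mathfrak k}}
\def\p{{\mathfrak p}}
\def\z{{\mathfrak z}}
\def\rr{{\mathfrak r}}
\def\Qb{\overline{\mathbf Q}}
\def\cX{{\mathcal X}}
\def\cW{{\mathcal W}}
\def\cM{{\mathcal M}}
\def\cS{{\mathcal S}}
\def\cJ{{\mathcal J}}
\def\cU{{\mathcal U}}
\def\bF{{\mathbf F}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Spin}{Spin}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Mp}{Mp}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\SL}{SL}
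\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Wh}{Wh}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\diag}{diag}

\begin{document}
\title{Automatic convergence and arithmeticity of modular forms on split $E_7$ and $E_8$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study cusp forms on the split groups $E_7$ and $E_8$ that generate a scalar Borel--de Siebenthal discrete series, of weight at least $27$ and $45$ respectively. They have scalar Fourier coefficients, indexed by definite three-forms in seven variables for $E_7$ and by definite half-spinors of $\Spin(7,7)$ for $E_8$. We characterize these coefficients by linear relations defined over $\Qb$, with no growth condition. It follows that, in every level, these cusp forms have a basis whose Fourier coefficients are algebraic numbers.
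\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
A holomorphic cusp form on a tube domain is a linear combination of cusp forms with algebraic Fourier coefficients. The usual explanation is that such forms live on varieties defined over number fields. No such explanation is available when the symmetric space is not Hermitian.

Even so, the quaternionic groups carry an arithmetic theory of modular forms. It originates in work of Gross--Wallach \cite{GW}, Wallach \cite{W03} and Gan--Gross--Savin \cite{GaGS}, and its Fourier expansion was found by Pollack \cite{PolFE}. Pollack proved that the cusp forms have a basis with algebraic coefficients on $G_2$ in even weight at least $6$ \cite{PolG2}, and on the quaternionic groups of type $F_4$, $E_6$, $E_7$, $E_8$ of rational rank four \cite{PolAC}.

Exactly two exceptional real forms of rank at least two have discrete series and are neither Hermitian nor quaternionic. They are split $E_7$ and split $E_8$. This paper gives an arithmetic theory of modular forms on both.

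\subsection{Algebraicity of Fourier coefficients}\label{sub:intro1}
Let $G$ be the split simply connected group of type $E_7$ or $E_8$ over $\Q$, and $K$ a maximal compact subgroup of $G(\R)$. Let $P=MN$ be the maximal parabolic subgroup attached to the simple root in the table below (Bourbaki numbering). Set $Z=[N,N]$ and let $\cX$ be the dual of $N/Z$.
\[
\begin{array}{c|c|c|c|c|c|c|c}
G&\text{root}&M^{der}&\cX&\Lie K&V_\ell&\ell_0&\ell_1\\ \hline
E_7&\alpha_2&\SL_7&\wedge^3\Q^7&\mathfrak{su}(8)&\Sym^{2\ell}(\C^8)&10&27\\
E_8&\alpha_1&\Spin(7,7)&\text{half-spin}&\mathfrak{so}(16)&\mathrm{Harm}^{2\ell}(\C^{16})&16&45
\end{array}
\]
Here $\mathrm{Harm}$ denotes harmonic polynomials. Call $X\in\cX(\R)$ \emph{definite} if its stabilizer in $M(\R)$ is compact. For $E_7$ these are the three-forms that define the octonion division algebra.

For $\ell\geq\ell_0$ there is a discrete series representation $\pi=\pi_\ell$ of $G(\R)$ with minimal $K$-type $V_\ell$. These are the scalar Borel--de Siebenthal discrete series \cite{OW}. The representation $\pi_\ell$ is integrable when $\ell\geq\ell_1$, and \emph{we assume $\ell\geq \ell_1$ throughout}. We always work with smooth vectors.

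A \emph{cuspidal modular form of weight $\ell$} is a continuous $G(\R)$-map $\varphi$ from $\pi$ to the smooth cusp forms on $G(\Q)\backslash G(\A)$ of some level. Restricting $\varphi$ to $V_\ell$ turns it into a vector-valued cusp form. Write $S_\ell(G)$ for the space of all such $\varphi$.

We show that $\pi$ has a one-dimensional space of $(N(\R),\psi_X)$-equivariant functionals for $X$ in a certain $M(\R)$-orbit $\Omega$ of definite vectors. Fix $X_0\in\Omega(\Q)$ and a nonzero functional $\cW_{X_0}$. For each $X\in\Omega(\Q)$ choose $m_X\in M(\R\cap\Qb)$ with $X=X_0\cdot m_X$, and set $\cW_X=\cW_{X_0}\circ\pi(m_X)$. Another choice of $m_X$ changes $\cW_X$ by a root of unity. The constant term of $\varphi$ along $Z$ is then
\begin{equation}\label{eq:FE}
\varphi_Z(v)(g_fg_\infty)=\sum_{X\in\Omega(\Q)}a_X(g_f)\,\cW_X(\pi(g_\infty)v),\qquad v\in\pi.
\end{equation}
We call the functions $a_X:G(\A_f)\to\C$ the \emph{Fourier coefficients} of $\varphi$.

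\begin{theorem}[Algebraicity Theorem]\label{thm:alg}
Suppose that $G$ is split $E_7$ and $\ell\geq27$, or that $G$ is split $E_8$ and $\ell\geq45$. In every level, the cuspidal modular forms of weight $\ell$ have a basis for which all the numbers $a_X(g_f)$ are algebraic.
\end{theorem}

We do not treat the weights below $\ell_1$, or the non-scalar discrete series. We prove Theorem \ref{thm:alg} by characterizing $S_\ell(G)$ algebraically, following the general plan of \cite{PolAC}. For $E_8$, the algebraicity theorem of \cite{PolAC} for $E_6$ is also one of our inputs.

\subsection{The Heisenberg expansion}
Let $P_1=M_1N_1$ be the Heisenberg parabolic subgroup of $G$. The characters $w$ of $N_1$ form a space with a quartic form $q$. If $q(w)<0$, the connected stabilizer $H_w\subseteq M_1$ is a quasi-split form of $\SU(3,3)$ when $G=E_7$, and of quaternionic $E_6$ when $G=E_8$.

\begin{theorem}[Fourier and Heisenberg expansions]\label{thm:exp}
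Let $\varphi\in S_\ell(G)$.
\begin{enumerate}
\item The expansion \eqref{eq:FE} holds, and the $a_X$ determine $\varphi$.
\item The Fourier coefficient $\varphi_w$ along $N_1$ vanishes unless $q(w)<0$. In that case its restriction to $H_w$ is a cusp form of weight $\ell$, which is holomorphic if $G=E_7$ and quaternionic if $G=E_8$.
\end{enumerate}
\end{theorem}

The Fourier coefficients of the forms in (2) are finite sums of values of the $a_X$. So the $a_X$ satisfy two families of linear relations. The \emph{$P$-symmetries} express invariance under $P(\Q)$. The \emph{$H$-symmetries} say that these finite sums are the coefficients of cusp forms on the groups $H_w$. Any collection $\{a_X\}$ of some level that satisfies both will be called a \emph{formal modular form}; see Definition \ref{def:formal}.

\subsection{Converse theorem}
A formal modular form has well-defined Heisenberg coefficients $\varphi_w$. Let $\cM(D)$ be the largest sup norm of those with $|q(w)|\leq D$, normalized as in section \ref{sec:formal}.

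\begin{theorem}[Converse Theorem]\label{thm:conv}
If $\cM(D)$ is bounded by a polynomial in $D$, then the formal modular form is the Fourier expansion of an element of $S_\ell(G)$.
\end{theorem}

To prove this we derive from the $P$- and $H$-symmetries a further $\SL_2$-symmetry, attached to a third parabolic subgroup $Q$. That symmetry lets us glue the constant terms along the various root subgroups into one automorphic function.

\subsection{The automatic convergence theorem}
The growth hypothesis always holds.

\begin{theorem}[Automatic Convergence]\label{thm:auto}
For every formal modular form, $\cM(D)$ is bounded by a polynomial in $D$.
\end{theorem}

For holomorphic forms, results of this type go back to Aoki \cite{Aoki}, Ibukiyama--Poor--Yuen \cite{IPY} and Bruinier--Raum \cite{BR}; see \cite{PolHol,Raum} for recent general versions. The idea of combining a quantitative Sturm bound with an induction on the discriminant is due to Pollack \cite{PolAC}. A direct adaptation of his argument would require a sharp Sturm bound on $H_w$, uniform as $w$ and the field $\Q(\sqrt{q(w)})$ vary. We do not have such a bound. Instead we use Siegel's lemma to choose a conjugate of $Q$ adapted to a point where $|\varphi_w|$ is nearly maximal. The associated Fourier--Jacobi series involves infinitely many weights and is not yet known to converge. We truncate it by $\SO(2)$-type and apply a Sturm bound on $\SL_2$ that is uniform in the weight.

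\subsection{Algebraic characterization}
Let $S_\ell^{alg}(G)$ be the space of formal modular forms. Theorems \ref{thm:exp}, \ref{thm:conv} and \ref{thm:auto} combine to give our main result.

\begin{theorem}[Algebraic characterization]\label{thm:main}
The Fourier expansion is an isomorphism from $S_\ell(G)$ onto $S_\ell^{alg}(G)$.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm:alg}]
Fix a level. By Theorem \ref{thm:main}, the formal modular forms of that level form a space of finite dimension $r$. Choose $r$ pairs $(X,g_f)$ such that evaluation at them is an isomorphism onto $\C^r$, and let $a$ be a member of the dual basis. Let $\sigma:\C\to\Qb$ be a $\Qb$-linear projection. By Lemma \ref{lem:sigma}, $\sigma\circ a$ is a formal modular form of the same level. It agrees with $a$ at the chosen pairs, so $a=\sigma\circ a$.
\end{proof}

\section{Notation}
In this section we fix notation and collect the invariant theory that we need.

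\subsection{The groups and two gradings}
We regard $G$ as a Chevalley group over $\Z$, with root vectors $e_\gamma$ and root subgroups $U_\gamma$. We take $K$ to be fixed by the Chevalley involution, and put $K_f=G(\widehat\Z)$. Let $\varpi$ be the fundamental weight attached to $P$, and $p$ the corresponding grading of $\g=\Lie G$. Let $\beta$ be the highest root. Set $p_1=\beta^\vee$ and $p_2=p-p_1$, and let $\g_{i,j}$ be the part of $\g$ where $(p_1,p_2)=(i,j)$. The dimensions are
\[
\begin{array}{c|cccccc}
&\g_{2,0}&\g_{1,1}&\g_{0,2}&\g_{1,0}&\g_{0,1}&\g_{1,-1}\\ \hline
E_7&1&6&0&20&15&6\\
E_8&1&12&1&32&32&12
\end{array}
\]
This table, and our later statements about roots, can be checked in coordinates $x_0,\dots,x_7$ in which $p=2x_0$. The roots of $E_7$ are the $\epsilon_i-\epsilon_j$ and the $\frac12\sum\pm\epsilon_i$ with four minus signs, and $\beta=\epsilon_0-\epsilon_7$. The roots of $E_8$ are the usual ones, and $\beta=\epsilon_0+\epsilon_1$. For $E_8$ we write $\beta'$ for the root in $\g_{0,2}$, so that $p_2=\beta'^\vee$.

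We have $\z=\Lie Z=\g_{2,0}\oplus\g_{1,1}\oplus\g_{0,2}$ and $\cX=(\g_{1,0}\oplus\g_{0,1})^\vee$. The grading $p_1$ defines $P_1$, and
\[N_1/U_\beta=W=\g_{1,-1}\oplus\g_{1,0}\oplus\g_{1,1}.\]
Let $\nu$ be the character by which $M_1$ acts on $e_\beta$. Put $M_0=M\cap M_1$ and $U=\exp\g_{1,-1}$, so that $M\cap P_1=M_0U$. We embed $W_0^\vee=\g_{1,0}^\vee$ in $W^\vee$ by extension by zero. For $X\in\cX$, let $w(X)\in W_0^\vee$ be its restriction to $\g_{1,0}$.

Groups act on dual spaces on the right, by $X\cdot m=X\circ\Ad(m)$. A fixed character $\psi$ of $\Q\backslash\A$ turns linear forms $X,w,\dots$ into characters $\psi_X,\psi_w,\dots$ of unipotent groups. We write $[S]=S(\Q)\backslash S(\A)$. Subscripts on functions denote Fourier coefficients and constant terms.

\subsection{The Freudenthal structure}\label{sub:freud}
Let $\delta$ be a root with $p_1(\delta)=1$; all such roots are conjugate under the Weyl group of $M_1$. Let $\SL_2^\delta$ be the associated $\SL_2$. The grading $\kappa=2\beta^\vee-\delta^\vee$ defines a parabolic subgroup $Q=M_QN_Q$, with graded pieces
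\[\Lie N_Q=(J\otimes v_1\oplus J\otimes v_2)\oplus J^\vee\oplus(\g_\beta\oplus\g_{\beta-\delta}).\]
Here $J$ is the split cubic Jordan algebra of dimension $15$ or $27$, with norm $N_J$, and $v_1,v_2$ is the standard basis for $\SL_2^\delta$. The other simple factor of $M_Q$ is $M_J^1=\SL_6$ or $E_6$. We write $w=(a,B,C,d)$ for the restrictions of $w\in W^\vee$ to $\g_{\beta-\delta}$, $J^\vee$, $J\otimes v_1$ and $\g_\delta$. With suitable signs,
\[q(w)=(ad-(B,C))^2+4aN_J(C)+4dN_J(B)-4(B^\#,C^\#),\qquad q(w\cdot m)=\nu(m)^2q(w).\]
Suppose that $\lambda$ is a cocharacter of $M_1$ with $\nu\circ\lambda=1$, and that the $\lambda$-weights of $w$ are all $\geq0$ or all $\leq0$. Then $q(w)$ depends only on the weight zero part of $w$. We call this the \emph{weight principle}.

We use the following standard facts, over $F=\Q$ or $\R$; see \cite{Kr,SK}.
\begin{enumerate}
\item[(F1)] Every nonzero $w$ is $M_1(F)$-conjugate to some $(1,0,C,d)$ with $C$ diagonal. If $\g_\delta\subseteq\g_{1,0}$, then $p_2$ is a rational cocharacter of $M_J^1$, and $W_0^\vee$ is the Freudenthal space of its fixed subalgebra of $J$, which we may take to contain the diagonal. So every $w$ is conjugate into $W_0^\vee$, and the same normal form holds for $M_0$ acting on $W_0^\vee$.
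\item[(F2)] If $q(w)\neq0$, the connected stabilizer $H_w$ is simply connected of type $A_5$ or $E_6$. It contains a split $\Sp_6$ or $F_4$, and it is quasi-split with splitting field $F(\sqrt{q(w)})$. The real $w$ with $q(w)<0$ form one $M_1(\R)$-orbit.
\item[(F3)] There is a quadratic covariant $j_w\in\Lie M_1^{der}$, with $j_{w\cdot m}=\nu(m)\Ad(m)^{-1}j_w$ and $(\ad j_w)^3=q(w)\ad j_w$ on $\Lie M_1$. If $q(w)\neq0$, its centralizer in $\Lie M_1^{der}$ is $\Lie H_w\oplus Fj_w$.
\end{enumerate}

Now let $w\in W_0^\vee$ with $q(w)\neq0$. Then $p_2$ fixes $w$ and defines a parabolic subgroup $P_w=L_wN_w$ of $H_w$. It is the Siegel parabolic in type $A_5$ and the Heisenberg parabolic in type $E_6$. If $w(X)=w$, let $y(X)$ be the restriction of $\psi_X$ to $N_w$. The $M_1$-orbit of $w$ is open, so $w\cdot\g_{0,1}=\g_{1,-1}^\vee$. Hence $w([\,,\,])$ is a perfect pairing between $\g_{1,-1}$ and $\g_{0,1}/(\g_{0,1}\cap\Lie N_w)$. In particular $U$ acts simply transitively on the $X$ with given $w(X)$ and $y(X)$.

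\begin{lemma}\label{lem:conj}
If $q(w)\neq0$, $m\in M_1(F)$, and both $w$ and $w\cdot m$ lie in $W_0^\vee(F)$, then $m\in H_w(F)M_0(F)$.
\end{lemma}
\begin{proof}
The cocharacters $p_2$ and $\Ad(m)p_2$ of $H_w$ are defined over $F$ and have the same Dynkin type. So they are conjugate under $H_w(F)$. The centralizer of $p_2$ in $M_1$ is $M_0$.
\end{proof}

\subsection{Definite vectors}
By \cite{SK}, the $M^{der}$-invariants on $\cX$ are generated by a polynomial $\Delta$ of degree $7$ or $8$, and $\{\Delta\neq0\}$ is a single complex $M$-orbit. We call its points \emph{nondegenerate}. Their stabilizers have identity component of type $G_2$, respectively $G_2\times G_2$, acting on $\z$ as $7$, respectively $7\oplus7$. They lie in the even nilpotent orbit $A_2+3A_1$, respectively $2A_2$, whose Jacobson--Morozov parabolic is $P$.

The definite vectors are nondegenerate. They form one $M(\R)$-orbit for $E_8$, and two orbits for $E_7$, distinguished by the sign of $\Delta$; see \cite{Dj}.

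\begin{lemma}\label{lem:definite}
\begin{enumerate}
\item If $X$ is definite, then $(M_0U)(\R)$ is transitive on $X\cdot M(\R)$, one has $q(w(X))<0$, and $y(X)$ has compact stabilizer in $L_w(\R)$.
\item If $X\in\cX(\R)$ is not definite, it is a limit of nondegenerate vectors that are not definite.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) The quotient $M/M_0U$ is the variety of lines in $\z$ for $E_7$, and of isotropic lines for $E_8$. Its real points are $S^6/\pm1$, respectively $(S^6\times S^6)/\pm1$, and the compact stabilizer of $X$ is transitive on them. This gives the first claim. So $w=w(X)$ has an open $M_0$-orbit, and $q(w)\neq0$.

If $l\in L_w(\R)$ fixes $y(X)$, then $lu$ fixes $X$ for some $u\in U(\R)$. So the stabilizer of $y(X)$ is compact. Its dimension is at least $17-9=8$, respectively $36-20=16$. If $q(w)>0$, then $H_w$ is split and a maximal compact subgroup of $L_w(\R)$ has dimension $6$, respectively $15$. Hence $q(w)<0$.

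(2) We may assume $\Delta(X)=0$. By the Hilbert--Mumford criterion over $\R$ \cite{Bi}, after translating $X$ there is a dominant cocharacter $\lambda$ of $M^{der}$ with $X\cdot\lambda(t)\to0$ as $t\to\infty$. Since $\langle\beta,\lambda\rangle\geq0$, this forces $q(w(X))=0$. The normal form (F1), in which $q=d^2+4N_J(C)$, shows that $w(X)$ is a limit of elements of $W_0^\vee(\R)$ with $q>0$. So $X$ is a limit of nondegenerate $X'$ with $q(w(X'))>0$. These are not definite, by (1).
\end{proof}

\section{The discrete series}
In this section we realize $\pi$ as a quotient of a degenerate principal series, which bounds its generalized Whittaker functionals. For related embeddings, see \cite{KW,W03}.

Write $\g_\C=\k\oplus\p$ for the Cartan decomposition. On a compact Cartan subalgebra, choose the positive system whose only noncompact simple root is the one in the table of subsection \ref{sub:intro1}. The positive noncompact roots sum to $\ell_0\varpi$. Thus $\pi$ has Harish-Chandra parameter and minimal $K$-type
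\[\Lambda=\rho+(\ell-\ell_0)\varpi=\rho_M+s_\ell\varpi,\qquad\lambda=\Lambda+\rho-2\rho_c=\ell\varpi,\]
where $s_\ell=\ell-3$ for $E_7$ and $s_\ell=\ell-\frac92$ for $E_8$. By \cite{HS}, $\pi$ is integrable if $|\langle\Lambda,\gamma^\vee\rangle|>\frac12\sum_{\alpha>0}|\langle\alpha,\gamma^\vee\rangle|$ for every noncompact root $\gamma$. This reads $\ell-\ell_0+1>17$, respectively $29$, which is the condition $\ell\geq\ell_1$.

For a character $\varepsilon$ of the component group of $M(\R)$, let $I(s)$ be the smooth normalized induction of $\varepsilon|\varpi|^s$ from $P(\R)$ to $G(\R)$.

\begin{proposition}\label{prop:quot}
For some $\varepsilon$ and some $s_0\in\{\pm s_\ell\}$, the representation $\pi$ is a quotient of $I(s_0)$.
\end{proposition}
\begin{proof}
We embed the Harish-Chandra module of $\pi$ in some $I(s)$. The same proof embeds its contragredient, and duality and the Casselman--Wallach theorem then give a surjection $I(s_0)\to\pi$. Comparing infinitesimal characters gives $s_0=\pm s_\ell$.

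\emph{Step 1: a solution of the Schmid equation.} Put $V=V_\ell$. The $K$-module $\p$ is $\wedge^4\C^8$ or a half-spin representation. So $\p\otimes V=V^+\oplus V^-$ has exactly two irreducible constituents, where $V^+$ is the Cartan product.

Let $\iota=p(-1)$, an involution of $G$. Its fixed algebra is $\mathfrak{sl}_8$ or $\mathfrak{so}(8,8)$. So $\k^\iota$ is the symmetric subalgebra $\mathfrak{so}(8)\subseteq\mathfrak{su}(8)$, or $\mathfrak{so}(8)^2\subseteq\mathfrak{so}(16)$. It fixes a unique line $\C u$ in $V^*$. The group $K\cap M$ acts on this line through its component group, and this defines $\varepsilon$. Set $F(nmk)=\varepsilon(m)|\varpi(m)|^tk^{-1}u$.

Let $k_\gamma=e_\gamma-e_{-\gamma}$ and $p_\gamma=e_\gamma+e_{-\gamma}$, and let $T\in\p$ be the grading element of $p$. For $\gamma$ in $N$ we have $p_\gamma=2e_\gamma-k_\gamma$, so $(p_\gamma F)(1)=k_\gamma u$. Also $[k_\gamma,T]=-p(\gamma)p_\gamma$, and $k_\gamma u=0$ when $p(\gamma)$ is even. So the gradient of $F$ at $1$ is
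\[c\,t\,(u\otimes T)+c'\sum_{\gamma>0}k_\gamma u\otimes[k_\gamma,T]\in V^*\otimes\p,\]
with nonzero constants $c,c'$. The sum is a multiple of the mixed Casimir operator applied to $u\otimes T$, and that operator is a scalar on $(V^-)^*$. Hence for some $t$ the gradient vanishes on $V^-$. The components of $F$ then span a copy of $V$ in some $I(s)$, for which the action map $\p\otimes V\to I(s)$ kills $V^-$. Let $Y=U(\g)V$.

\emph{Step 2: the $K$-types of $Y$.} The $d$-th graded piece of $Y$, for the standard filtration, embeds in
\[E_d=(\Sym^d\p\otimes V)\cap(\p^{\otimes(d-1)}\otimes V^+).\]
Put $c(x)=\langle x,x+2\rho_c\rangle$, and let $\gamma_0$ be the highest weight of $\p$. On $E_d$, the mixed Casimir operator of $V$ with each factor $\p$ is the scalar $\langle\gamma_0,\lambda\rangle$. So a $K$-type $\mu$ of $E_d$ occurs in $V_\eta\otimes V$, for a $K$-type $\eta$ of $\Sym^d\p$ with
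\[c(\eta)=c(\mu)-c(\lambda)-2d\langle\gamma_0,\lambda\rangle.\]
As $\mu-\lambda$ is a weight of $V_\eta$, we have $c(\eta)\geq c(\mu-\lambda)$. This says $\langle\mu-\lambda,\lambda\rangle\geq d\langle\gamma_0,\lambda\rangle$. But $\mu-\lambda$ is a sum of $d$ noncompact roots, each pairing with $\lambda$ to $\pm\langle\gamma_0,\lambda\rangle$ according to its sign. So all of them are positive. Therefore
\begin{equation}\label{eq:big}
|\mu+2\rho_c|>|\lambda+2\rho_c|=|\Lambda+\rho|\qquad\text{if }d>0.
\end{equation}

\emph{Step 3: $Y\simeq\pi$.} We use Vogan's theory of lowest $K$-types \cite[Chapters 5 and 6]{Vo}. The constituent of $Y$ containing $V$ has lowest $K$-type $\lambda$, so it is $\pi$. Hence $Y$ has infinitesimal character $\Lambda$.

Let $\mu$ be a lowest $K$-type of any other constituent. Choose a positive system, with half-sum $\rho'$, for which $\mu+2\rho_c$ is dominant. By \cite{Vo} there are mutually orthogonal positive roots $\gamma_i$ and numbers $c_i\geq0$ with the following properties: $\lambda'=\mu+2\rho_c-\rho'+\sum c_i\gamma_i$ is orthogonal to the $\gamma_i$, and the infinitesimal character is represented by an element of $\lambda'+\sum\C\gamma_i$. Thus $\lambda'$ is the midpoint of two Weyl conjugates of $\Lambda$. So $|\mu+2\rho_c|\leq|\lambda'+\rho'|\leq|\Lambda+\rho|$, which contradicts \eqref{eq:big}.
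\end{proof}

Write $\Wh_X$ for the space of continuous $(N(\R),\psi_X)$-equivariant functionals on a representation. The Jacobson--Morozov parabolic of an even orbit is very nice in the sense of Wallach, so we have the following theorem.

\begin{theorem}[Wallach \cite{W06}]\label{thm:wallach}
Let $X$ be nondegenerate. The Jacquet integral $\cW_{X,s}$ on $I(s)$ extends to an entire family of continuous functionals. For every $s$ it is nonzero and spans $\Wh_X(I(s))$.
\end{theorem}

In particular $\dim\Wh_X(\pi)\leq1$ for nondegenerate $X$. The connected stabilizer of $X$ is semisimple, so it acts trivially on this space. Let $\Omega$ be the set of definite $X$ with $\Wh_X(\pi)\neq0$.

\begin{lemma}\label{lem:Omega}
The set $\Omega$ contains at most one $M(\R)$-orbit.
\end{lemma}
\begin{proof}
Only $E_7$ needs an argument. The involution $\iota$ preserves $I(s_0)$ and acts on $\cX$ by $-1$. It is outer on $\mathfrak{su}(8)$, so $\pi^\iota\not\simeq\pi$. If both $X$ and $-X$ were in $\Omega$, the quotients $\pi$ and $\pi^\iota$ would give two independent elements of $\Wh_X(I(s_0))$.
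\end{proof}

\section{The Fourier and Heisenberg expansions}
In this section we prove Theorem \ref{thm:exp}. It is the only section that uses the integrability of $\pi$.

\subsection{Preliminaries}\label{sub:prelim}
A \emph{$\pi$-function} is a $G(\R)$-map $\Phi:\pi\to C^\infty(G(\A))$, right invariant under an open compact subgroup, such that $v\mapsto\Phi(v)(g_f)$ is continuous for each $g_f$. We often omit $v$ from the notation. The letter $\cS$ denotes a continuous seminorm on $\pi$. A series of $\pi$-functions \emph{converges absolutely} if for each $g_f$ one has a bound $\sum_i|\Phi_i(v)(g_f)|\leq\cS(v)$. Since $\pi$ has moderate growth, the sum of absolute values at $g_\infty g_f$ is then at most $\cS'(v)\|g_\infty\|^{C}$, with $C$ independent of $v$.

We often use \emph{integration by parts}, in the following form. Suppose that $\eta_\chi$ are functionals, equivariant for characters $\chi$ of a unipotent group, with $|\eta_\chi(v)|\leq(1+\|\chi\|)^C\cS(v)$. Applying the enveloping algebra of that group to $v$ gives $|\eta_\chi(v)|\leq(1+\|\chi\|)^{-j}\cS_j(v)$ for every $j$.

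We also use \emph{root exchange}; see \cite[Section 7.1]{GRS}, and \cite[Sections 2 and 6]{GoGS} for both the archimedean and the global statements. Let $w=w(X)$ satisfy $q(w)\neq0$, and put $y=y(X)$. For an $(N,\psi_X)$-equivariant functional or $\pi$-function $A$, set $A^\flat(g)=\int_UA(ug)\,du$, over $\R$ or over $\A$. The integral converges by integration by parts. By the perfect pairing of subsection \ref{sub:freud} and Fourier inversion, $A\mapsto A^\flat$ is a bijection onto the $(N_1N_w,\psi_wy)$-equivariant objects. If $\Phi$ is left invariant under $(UN)(\Q)$, then
\begin{equation}\label{eq:exch}
(\Phi_w)_y=(\Phi_X)^\flat.
\end{equation}

\begin{lemma}\label{lem:elem}
\begin{enumerate}
\item A nonzero smooth function on $[\SL_3]$ has a nonzero constant term along each root subgroup.
\item Let $(H,N')$ be $(G,N_1)$ or $(H_w,N_w)$, and let $f$ be smooth on $[H]$. Suppose $f_\chi=0$ for every character $\chi$ of $N'$ that is fixed by a nontrivial dominant rational cocharacter. Then $f$ is cuspidal.
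\end{enumerate}
\end{lemma}
\begin{proof}
For (1), expand along a two-dimensional unipotent radical containing the root subgroup. Each of its characters is $\SL_2(\Q)$-conjugate to one that is trivial on the root subgroup. For (2), let $V$ be the unipotent radical defined by a dominant cocharacter. It contains $[N',N']$. So $f_V$ is an integral of $\sum f_\chi$, the sum over the $\chi$ trivial on $V\cap N'$, and these $\chi$ are fixed by the cocharacter.
\end{proof}

Because $\pi$ is integrable, its smooth matrix coefficients are integrable over every closed unimodular subgroup. For a unipotent $\Q$-subgroup $V$ with a character $\chi$, put
\[c_\chi(v,v')=\int_{V(\R)}\langle\pi(n)v,v'\rangle\overline{\chi(n)}\,dn.\]
For $\varphi\in S_\ell(G)$ and a $K$-finite unit vector $v'$, Schur orthogonality gives $\varphi(v)=d_\pi\int\langle v,\pi(g)v'\rangle\varphi(\pi(g)v')\,dg$. The integral converges uniformly, as cusp forms are bounded. Hence
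\begin{equation}\label{eq:repro}
\varphi_\chi(v)(g_f)=d_\pi\int_{V(\R)\backslash G(\R)}c_\chi(v,\pi(g)v')\,\varphi_\chi(v')(gg_f)\,dg.
\end{equation}
In particular $\varphi_\chi\neq0$ implies $c_\chi\neq0$.

\subsection{The support of the Fourier coefficients}
\begin{proposition}\label{prop:support}
Let $\varphi\in S_\ell(G)$. Then $\varphi_X=0$ unless $X\in\Omega$, and $\varphi_w=0$ unless $q(w)<0$. If every $\varphi_X$ vanishes, then $\varphi=0$.
\end{proposition}
\begin{proof}
Suppose $X$ is nondegenerate and not definite, and let $S$ be its connected real stabilizer. The functional $c_X(\cdot,v')$ lies in $\Wh_X(\pi)$, so $s\mapsto c_X(\pi(s)v,v')$ is constant on $S$. It is also integrable, and $S$ is not compact. So $c_X=0$. Now $c_X$ is continuous in $X$, so by Lemma \ref{lem:definite}(2) it vanishes for every $X$ that is not definite. With \eqref{eq:repro} this gives the first claim.

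Suppose $\varphi_w\neq0$. By (F1) we may assume that $w$ is zero or in diagonal normal form in $W_0^\vee$. We claim that $(\varphi_w)_Z\neq0$. For $E_7$ this is clear, since $Z\subseteq N_1$ and $\psi_w$ is trivial on $Z$. For $E_8$, $w$ is fixed by a split $\Spin(8)$ containing $U_{\beta'}$, and we apply Lemma \ref{lem:elem}(1). In both cases
\[(\varphi_w)_Z(g)=\int_{[U]}\sum_{w(X)=w}\varphi_X(ug)\,du.\]
So $\varphi_X\neq0$ for some $X$ with $w(X)=w$, and $q(w)<0$ by Lemma \ref{lem:definite}(1). Finally, if all $\varphi_X$ vanish then so do all $\varphi_w$, and $\varphi=0$ by Lemma \ref{lem:elem}(1).
\end{proof}

Poincar\'e series formed from integrable matrix coefficients show that $S_\ell(G)\neq0$. So $\Omega$ is nonempty, and it is a single orbit by Lemma \ref{lem:Omega}. This proves Theorem \ref{thm:exp}(1).

\subsection{Modular forms on $H_w$}
For real $w$ with $q(w)<0$, let $\tau_w$ be the scalar discrete series of weight $\ell$ of $H_w(\R)$. For $E_8$ this is the quaternionic representation with minimal $K$-type $\Sym^{2\ell}(\C^2)\boxtimes1$. For $E_7$ it is the holomorphic representation with minimal $K$-type $\det^\ell$, where the choice between the two complex structures is fixed by the next proposition.

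\begin{proposition}\label{prop:tau}
Let $w\in W_0^\vee(\R)$ with $q(w)<0$.
\begin{enumerate}
\item The characters $y(X)$, for $X\in\Omega$ with $w(X)=w$, are exactly the positive definite characters of $N_w(\R)$. There is a continuous $H_w(\R)$-surjection $\pr_w:\pi\to\tau_w$ through which $\cW^\flat$ factors, for all these $X$ and all $\cW\in\Wh_X(\pi)$.
\item If $w$ is rational and $\varphi\in S_\ell(G)$, then $h\mapsto\varphi_w(v)(hg_f)$ is a cusp form on $H_w$ that depends only on $\pr_w(v)$.
\end{enumerate}
\end{proposition}
\begin{proof}
Start with a rational $w$, and $\varphi$, $g_f$ for which the functions in (2) are not all zero. By Proposition \ref{prop:support} such data exist. Write $H=H_w$. By \eqref{eq:exch}, these functions have $N_w$-coefficients only at characters $y(X)$ with $X\in\Omega$. These have compact stabilizers, so the functions are cuspidal by Lemma \ref{lem:elem}(2). Their closure in $L^2([H])$ is therefore a direct sum of irreducible representations of $H(\R)$.

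Let $\tau$ be the smooth vectors of one summand. Orthogonal projection gives a nonzero map $\pi\to\tau$. It is onto, because $\tau$ is algebraically irreducible under the Schwartz algebra \cite[Chapter 11]{W92}. By Lemma \ref{lem:elem}(1), $\tau$ has a nonzero coefficient at some $y=y(X)$ with $X\in\Omega$. By root exchange and uniqueness, the pullback of this coefficient to $\pi$ is a multiple of $\cW_X^\flat$. So $\tau$ is isomorphic to the space $\tau(X)$ of functions $h\mapsto\cW_X^\flat(\pi(h)v)$ on $H(\R)$. We identify it in three steps.

\emph{Step 1: $\tau$ is tempered.} Let $\chi$ be the character $\psi_wy$ of $N_1N_w$. By \eqref{eq:repro} we have $c_\chi\neq0$, so $\cW_X^\flat=c_\chi(\cdot,v')$ for some $v'$. Matrix coefficients are integrable on $(N_1H)(\R)$, so the functions in $\tau(X)$ are integrable modulo $N_w(\R)$. They are also bounded, being multiples of Fourier coefficients of $\varphi$. So $\tau$ embeds in $L^2(N_w(\R)\backslash H(\R),y)$, which is tempered because $N_w(\R)$ is amenable.

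\emph{Step 2: $\tau$ is a subquotient of a degenerate principal series.} Let $s_\beta$ be the reflection in $\beta$. For $f\in I(s)$ and $\mathrm{Re}(s)$ large, consider the function
\[h\longmapsto\int_{\exp(\g_{1,1})\backslash N_1(\R)}f(s_\beta nh)\overline{\psi_w(n)}\,dn.\]
The parabolic $s_\beta^{-1}Ps_\beta$ has grading $p_2-p_1$. It contains $\exp(\g_{1,1})$ and $P_w$, and the remaining roots of $N_1$ lie in the opposite radical. So the integral converges, and transforms on the left under $P_w(\R)$ by a character. Its exponent on $p_2$ is
\[s\,\varpi(p_2)+\rho_P(p_2)-\dim\g_{1,-1}=s\,\varpi(p_2)+\rho_{P_w}(p_2),\]
since $\frac{21}2-6=\frac92$ and $23-12=11$. Moreover $\varpi(p_2)=\frac32$, respectively $2$, so $\varpi$ restricts to the fundamental weight $\varpi_w$ of $P_w$. We obtain a map from $I(s)$ to $I_H(s)$, the normalized induction from $P_w(\R)$ of $|\varpi_w|^s$ times a fixed sign character.

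Its composite with the Jacquet integral of $I_H(s)$ is an absolutely convergent integral over an orbit of $N_1N_w$ on $P\backslash G$, so it is nonzero. By uniqueness it is a multiple of $\cW_{X,s}^\flat$. Thus $\cW_{X,s}^\flat$, which is entire in $s$, factors through $I_H(s)$ when $\mathrm{Re}(s)$ is large.

Let $K_H\subseteq H(\R)$ be maximal compact, $\mu$ a $K_H$-type of $\tau$ with idempotent $e_\mu$, and $u\in U(\Lie H)^{K_H}$. Let $R_s$ be the characteristic polynomial of $u$ on $e_\mu I_H(s)$; it depends polynomially on $s$. The identity $\cW_{X,s}^\flat(h\,R_s(u)e_\mu f)=0$ holds for large $\mathrm{Re}(s)$, hence for $s=s_0$. So every eigenvalue of every such $u$ on $e_\mu\tau$ is an eigenvalue on $e_\mu I_H(s_0)$. By the density theorem, the simple $U(\Lie H)^{K_H}$-module $\mathrm{Hom}_{K_H}(\mu,\tau)$ occurs in $\mathrm{Hom}_{K_H}(\mu,I_H(s_0))$. This module determines $\tau$, so $\tau$ is a subquotient of $I_H(s_0)$.

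\emph{Step 3: identification.} The infinitesimal character of $\tau$ is thus $\rho_{L_w}+s_\ell\varpi_w$. This equals $\rho_H+(\ell-6)\varpi_w$ in type $A_5$ and $\rho_H+(\ell-10)\varpi_w$ in type $E_6$, so it is regular and integral. By Step 1, $\tau$ is a discrete series. Translation to the wall of a simple root of $L_w$ kills $I_H(s_0)$, hence kills $\tau$. A discrete series survives translation to the wall of a noncompact simple root \cite{KZ}. So the only noncompact simple root for $\tau$ is the one defining $P_w$. Therefore $\tau$ is holomorphic, antiholomorphic or quaternionic, with minimal $K$-type $\ell\varpi_w$.

By Lemma \ref{lem:definite}(1), the same description of $\tau(X)$ holds for every $X\in\Omega$. By (F2) and Lemma \ref{lem:conj}, every $w$ as in the statement is some $w(X)$. In the quaternionic case $y(X)$ must then be positive definite \cite{W03,PolFE}. In type $A_5$ it is a definite Hermitian matrix. Only one sign occurs, because $\Delta$ has degree three in the $\g_{0,1}$-coordinates, and we call that sign positive.

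In both cases the positive definite characters form one $L_w(\R)$-orbit. So the $X\in\Omega$ above $w$ form one $(L_wU)(\R)$-orbit, and the kernel of $\pi\to\tau(X)$ depends only on $w$. This proves (1). For (2), we have shown that the projection to every summand factors through $\pr_w$.
\end{proof}

Together with (F1), this proves Theorem \ref{thm:exp}(2).

\section{Formal modular forms}\label{sec:formal}
In this section we define formal modular forms and establish the one estimate that holds for them a priori.

Let $\{a_X\}_{X\in\Omega(\Q)}$ be functions on $G(\A_f)$, all right invariant under one open compact subgroup. Define $\pi$-functions by $A_X(v)(g)=a_X(g_f)\cW_X(\pi(g_\infty)v)$, and set $A_X=0$ for $X\notin\Omega$.

\begin{definition}\label{def:formal}
The collection $\{a_X\}$ is a \emph{formal modular form} if it satisfies the following two conditions.
\begin{enumerate}
\item[(P)] $A_X(ng)=\psi_X(n)A_X(g)$ for $n\in N(\A)$, and $A_X(\gamma g)=A_{X\cdot\gamma}(g)$ for $\gamma\in M(\Q)$.
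\item[(H)] For each $w\in W_0^\vee(\Q)$ with $q(w)<0$ and each $g_f$, there is a continuous $H_w(\R)$-map $f_{w,g_f}$ from $\tau_w$ to the cusp forms on $H_w$ such that
\[f_{w,g_f}(\pr_wv)_{y(X)}(h)=\Big(\int_{U(\A_f)}a_X(uhg_f)\,du\Big)\cW_X^\flat(v)\]
for all $h\in H_w(\A_f)$ and all $X\in\Omega(\Q)$ with $w(X)=w$.
\end{enumerate}
\end{definition}

Given (P), the integrand in (H) is locally constant with compact support. We use the standard measures attached to a rational basis, so the integral is a finite $\Q$-linear combination of values of $a_X$. By Proposition \ref{prop:tau} and \eqref{eq:exch}, the Fourier coefficients of an element of $S_\ell(G)$ form a formal modular form.

\begin{lemma}\label{lem:sigma}
If $\{a_X\}$ is a formal modular form and $\sigma:\C\to\C$ is $\Qb$-linear, then $\{\sigma\circ a_X\}$ is a formal modular form.
\end{lemma}
\begin{proof}
The relations (P) involve only roots of unity. For (H) we use the following known fact: the weight $\ell$ cusp forms on $H_w$ have a basis whose Fourier coefficients, at all $h\in H_w(\A_f)$, are algebraic in the standard normalization. In the holomorphic case see \cite[Sections 9--10]{Sh}. In the quaternionic case $H_w$ is the simply connected group attached to the $3\times3$ Hermitian matrices over $\Q(\sqrt{q(w)})$, and the fact is \cite[Theorem 1.1]{PolAC}.

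It remains to compare normalizations. The $\Qb$-lines spanned by the standard Whittaker functionals of $\tau_w$ are compatible with translation by $L_w(\R\cap\Qb)$. So are the lines $\Qb\,\cW_X^\flat$. This group is transitive on the positive definite rational characters. So the two families of lines differ by a single constant, which does not affect the existence of an algebraic basis. Hence the space of coefficient systems allowed in (H) is stable under $\sigma$.
\end{proof}

\emph{For the rest of the paper we fix a formal modular form}, of level the principal congruence subgroup $K_f(n)$. Statements about it also apply to its right translates by $G(\A_f)$.

For $w$ as in (H), define
\[\varphi_w(v)(g)=f_{w,g_f}(\pr_w\pi(g_\infty)v)(1).\]
Forms on $H_w$ are determined by their $N_w$-coefficients. So (P) and (H) imply that $\varphi_w$ is an $(N_1,\psi_w)$-equivariant $\pi$-function, cuspidal automorphic on $H_w$, with $(\varphi_w)_{y(X)}=A_X^\flat$. They also imply that $\varphi_{w\cdot\gamma}(g)=\varphi_w(\gamma g)$ for $\gamma\in M_0(\Q)$. By (F1) and Lemma \ref{lem:conj}, we may use this formula with $\gamma\in M_1(\Q)$ to define $\varphi_w$ for every rational $w$ with $q(w)<0$. For all other $w$ we set $\varphi_w=0$.

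Fix $w_0\in W_0^\vee(\R)$ with $q(w_0)=-1$, and $v_0\in\pi$ with $\pr_{w_0}v_0\neq0$. Define
\[\|\varphi_w\|=\sup\{|\varphi_w(v_0)(mk_f)|:m\in M_1(\R),\ w\cdot m=w_0,\ k_f\in K_f\},\qquad\cM(D)=\max_{|q(w)|\leq D}\|\varphi_w\|.\]
Each $\|\varphi_w\|$ is finite, because cusp forms are bounded. It depends only on the $M_1(\Z)$-orbit of $w$, and it vanishes unless $w\in n^{-1}W^\vee(\Z)$. There are finitely many such orbits with $0<|q(w)|\leq D$ \cite{BHC}, so $\cM(D)$ is finite.

For $v\in\pi$, let $\cS_0(v)$ be the infimum of $\|\xi\|_{L^1}$ over the Schwartz functions $\xi$ on $H_{w_0}(\R)$ with $\xi\cdot\pr_{w_0}v_0=\pr_{w_0}v$. By algebraic irreducibility and the open mapping theorem, $\cS_0$ is a continuous seminorm. If $w\cdot m=w_0$, then $\varphi_w(v)(mk_f)$ depends only on $\pr_{w_0}v$, by Lemma \ref{lem:conj} over $\R$. Hence
\begin{equation}\label{eq:S0}
|\varphi_w(v)(mk_f)|\leq\cS_0(v)\|\varphi_w\|\qquad\text{if }w\cdot m=w_0.
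\end{equation}

\begin{lemma}\label{lem:basic}
For every $j$ there is a seminorm $\cS_j$ with $|\varphi_w(v)(k_f)|\leq\cS_j(v)\|w\|^{-j}\|\varphi_w\|$. Consequently, for $g\in G(\R)$ and $k_f\in K_f$,
\begin{equation}\label{eq:basic}
\sum_{|q(w)|\leq D}|\varphi_w(v)(gk_f)|\leq\cS(v)\|g\|^C\cM(D),
\end{equation}
where $\cS$ and $C$ do not depend on $D$.
\end{lemma}
\begin{proof}
The $w$ with $\|\varphi_w\|\neq0$ lie in a closed semialgebraic set $\{q\leq-c\}$ with $c>0$. So we can solve $w\cdot m=w_0$ with $\|m\|$ polynomially bounded in $\|w\|$. Applying \eqref{eq:S0} to $\pi(m)^{-1}v$ gives the bound with some positive power of $\|w\|$. Now integrate by parts.
\end{proof}

In particular $\Psi^{(t)}=\sum_{q(w)=t}\varphi_w$ converges absolutely for each $t$, and is left $P_1(\Q)$-invariant.

\begin{lemma}\label{lem:PsiZ}
One has $(\Psi^{(t)})_Z=\sum_{q(w(X))=t}A_X$, and this series converges absolutely.
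\end{lemma}
\begin{proof}
Only the $w$ that vanish on $\g_{1,1}$ and restrict to $w(X)$ on $\g_{1,0}$ contribute to $(\Psi^{(t)})_X$. They have $q(w)=q(w(X))$, by the weight principle for $p_2$. So this coefficient vanishes unless $q(w(X))=t<0$. In that case \eqref{eq:exch} gives $((\Psi^{(t)})_X)^\flat=A_X^\flat$, and $\flat$ is injective.
\end{proof}

\section{The Fourier--Jacobi expansion for $Q$}
Fix $\delta$ and $Q$ as in subsection \ref{sub:freud}, and let $B\in J(\Q)$. For an automorphic form, the sum $\sum_{C,d}\varphi_{(0,B,C,d)}$ is invariant under $\SL_2^\delta(\Q)$. We do not yet know that this sum converges for a formal modular form. In this section we prove versions of the invariance that do not require convergence. The statements are unchanged if all the data are conjugated by $M_1(\Q)$, and we use this freely.

\subsection{Degenerate indices}
Suppose $N_J(B)=0$. If $B^\#=0$ then $q(0,B,C,d)\geq0$ and there are no terms. So assume $B$ has rank two. Let $\rr=\{x\in J:B\times x=0\}$, and let $R\subseteq N_Q$ be the preimage of $\rr\otimes\Q^2$. Each $\xi=(c,c')\in(\rr\otimes v_1\oplus\rr\otimes v_2)^\vee$ defines, together with $B$, a character $\psi_{B,\xi}$ of $R$ that is fixed by $N_Q$.

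The value $q(0,B,C,d)$ is independent of $d$ and invariant under $\exp(J\otimes v_2)$. So it depends only on $B$ and $c=C|_\rr$, and we denote it by $q(B,c)$. The sum
\[F_{B,c}=\sum_{C|_\rr=c}\ \sum_d\varphi_{(0,B,C,d)}\]
therefore converges absolutely. Its Fourier expansion along $\rr\otimes v_2$ is $\sum_{c'}F_{B,(c,c')}$, where $F_{B,\xi}$ denotes the $\psi_{B,\xi}$-coefficient of $\Psi^{(q(B,c))}$.

\begin{proposition}\label{prop:deg}
For $\gamma\in\SL_2^\delta(\Q)$ one has $F_{B,\xi}(\gamma g)=F_{B,\xi\cdot\gamma}(g)$.
\end{proposition}
\begin{proof}
We first conjugate the data so that
\begin{equation}\label{eq:pos}
\g_\delta\subseteq\g_{1,-1},\qquad p_2\text{ fixes }B,\qquad Z\subseteq R,\qquad\psi_{B,\xi}|_Z=1.
\end{equation}
For $E_7$, take $\g_\delta\subseteq\g_{1,-1}$. Then $J^\vee=\wedge^2\Q^6$ and $\z=\g_\beta\oplus\g_{\beta-\delta}\oplus(e\wedge\Q^6)$ for a vector $e$. The alternating form $B$ is degenerate, so we can use $\SL_6(\Q)$ to put $e$ in its kernel. This gives \eqref{eq:pos}.

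For $E_8$, we may take $B=\diag(b,1,0)$. Then $\rr$ is the orthogonal complement of $B$ in the upper $2\times2$ block of $J$, a quadratic space of dimension nine and Witt index four. So $c$ and $c'$ both vanish on some nonzero isotropic $x\in\rr$. The stabilizer of $B$ contains $\Spin(\rr)$, so we may assume that $x$ is an off-diagonal root vector. After a Weyl conjugation, $x\otimes v_2$ spans $\g_{0,2}$. Then $\z=\g_\beta\oplus\g_{\beta-\delta}\oplus(x\times J)\oplus(x\otimes\Q^2)$, and \eqref{eq:pos} holds.

In this position $\SL_2^\delta\subseteq M$ and $R\subseteq P$, and $\Lie R$ is graded by $(p_1,p_2)$. Condition \eqref{eq:pos} also holds for $\xi\cdot\gamma$. Let $\cX_\xi$ be the set of rational $X$ such that $\psi_X=\psi_{B,\xi}$ on $R\cap N$. For $X\in\cX_\xi$, we can extend $w(X)$ to a functional on $W$ that vanishes on $\g_{1,1}$ and has the form $(0,B,C,d)$ with $C|_\rr=c$. By the weight principle, $q(w(X))=q(B,c)$. Lemma \ref{lem:PsiZ} now gives
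\[F_{B,\xi}(g)=\int_{[R]}\sum_{X\in\cX_\xi}A_X(rg)\,\overline{\psi_{B,\xi}(r)}\,dr.\]
Since $\gamma$ normalizes $R$ and $\cX_\xi\cdot\gamma=\cX_{\xi\cdot\gamma}$, the proposition follows from (P).
\end{proof}

\subsection{Some convergent series}
Let $\delta$ be any root with $p(\delta)=1$. Let $\widetilde N_i$ be the subgroup generated by the roots on which $2p-\delta^\vee$ is at least $i$. Then $Z\subseteq\widetilde N_3\subseteq\widetilde N_2\subseteq N$. The roots of $\widetilde N_2/\widetilde N_3$ are the roots of $p$-degree one orthogonal to $\delta$, so $\SL_2^\delta$ acts trivially on this quotient.

\begin{lemma}\label{lem:jacobi}
For a rational character $\chi$ of $\widetilde N_2/\widetilde N_3$, let $\cJ_\chi$ be the sum of the $A_X$ over all $X$ such that $\psi_X$ restricts to $\chi$ on $\widetilde N_2$. This series converges absolutely and is left invariant under $\SL_2^\delta(\Q)$.
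\end{lemma}
\begin{proof}
The Weyl group of $M$ is transitive on the roots of $p$-degree one. So by (P) we may assume $\g_\delta\subseteq\g_{0,1}$, and then $\SL_2^\delta\subseteq M_1$. For $X$ in the sum, $w(X)$ vanishes on the $\delta^\vee$-weight $-1$ part of $\g_{1,0}$, and is prescribed by $\chi$ on the weight zero part. So $t=q(w(X))$ is constant, by the weight principle. By Lemma \ref{lem:PsiZ}, $\cJ_\chi$ converges and is the $\chi$-coefficient of $\Psi^{(t)}$. Both $\chi$ and $\Psi^{(t)}$ are invariant under $\SL_2^\delta(\Q)$.
\end{proof}

\subsection{Nondegenerate indices}
Let $\Mp_2$ be the metaplectic double cover of $\SL_2$. A smooth cuspidal vector $f\in L^2([\Mp_2])$ is \emph{one-sided} if its Fourier coefficients $f_d$ vanish for all $d$ of one sign. We say that $f$ has \emph{weight} $k\in\frac12\Z$ if it transforms on the right by the $k$-th character of the cover of $\SO(2)$.

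\begin{lemma}\label{lem:onesided}
The one-sided forms of a given sign, weight $k$ and level form a finite-dimensional space. They satisfy $\|Yf\|_{L^2}\leq C_Y(1+|k|)\|f\|_{L^2}$ for $Y\in\mathfrak{sl}_2(\R)$, where $C_Y$ depends only on $Y$.
\end{lemma}
\begin{proof}
Say $f_d=0$ for $d<0$. Convolve $f$ on the right with a Schwartz function on the real upper unipotent group that annihilates the positive frequencies. The result vanishes at every point whose real component is upper triangular. These points are dense in $[\Mp_2]$, so the result is zero. Thus the unitary representation generated by $f$ has nonnegative spectrum for the unipotent group, and it is a sum of lowest weight representations. Only lowest weights in $(0,k]$ contribute to weight $k$. This gives the finiteness, and the usual formulas for the raising and lowering operators give the bound.
\end{proof}

Now return to a root $\delta$ with $p_1(\delta)=1$, and suppose $N_J(B)\neq0$. Every $w=(0,B,*,*)$ is an $\exp(J\otimes v_2)$-translate of a unique $(0,B,0,d)$, and $q(w)=4dN_J(B)$. Let $F_{B,d}$ be the sum of the $\varphi_w$ over this orbit. It is the $\psi_B$-coefficient of $\Psi^{(4dN_J(B))}$ along $[N_Q,N_Q]$.

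Let $S_B$ be the stabilizer of $B$ in $M_J^1$, a split $\Sp_6$ or $F_4$. Let $\omega$ be the Weil representation of $N_Q\rtimes(\Mp_2\times S_B)$ on $L^2(J(\A))$ with central character $\psi_B$. For a Schwartz function $\phi$, let $\theta_\phi$ be its theta series. For $h\in\Mp_2(\A)$ and $g\in G(\A)$, define $\bF_d(h)=\bF_d(v;h,g)\in L^2(J(\A))$ by
\[\langle\bF_d(h),\phi\rangle=\int_{[N_Q]}F_{B,d}(v)(uhg)\overline{\theta_\phi(uh)}\,du.\]
By the Stone--von Neumann theorem, $\|\bF_d(h)\|$ is the norm of $u\mapsto F_{B,d}(v)(uhg)$ in $L^2([N_Q])$. Unfolding the integral, as in \cite[Section 5]{PolAC}, shows that $\bF_d$ transforms on the left under $U_\delta(\A)$ by $x\mapsto\psi(dx)$. Let $\bF_{d,k}$ be its component of weight $k$.

\begin{proposition}\label{prop:nondeg}
For fixed $v$, $g$, $\phi$ and $k$, the functions $\langle\bF_{d,k},\phi\rangle$, for $d\in\Q$, are the Fourier coefficients of a one-sided cusp form of weight $k$.
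\end{proposition}
\begin{proof}
Only $d$ with $dN_J(B)<0$ occur. Let $\mathcal N$ be the space of one-sided forms of this sign and weight $k$, of a level that fixes $\phi$ and lies in $gK_f(n)g^{-1}$. It is finite-dimensional. So it suffices to show that our functions satisfy every finite linear relation $\sum_ic_if_{d_i}(h_i)=0$ that holds on $\mathcal N$.

Replace $(\phi,g)$ by $(\omega(s)\phi,sg)$, for $s\in S_B(\A)$. This does not change the level, and it makes the left side of the relation a smooth function on $[S_B]$. We must show that this function is zero.

Conjugate so that $\g_\delta\subseteq\g_{1,0}$ and $B$ is diagonal. Then $p_2$ fixes $B$, and defines the Siegel or Heisenberg parabolic of $S_B$, with radical $N_B$. By Lemma \ref{lem:elem}(1), it is enough to show that the coefficient of our function at each character $y$ of $[N_B]$ vanishes. Put $\cU=N_QN_B$. The $y$-coefficient of $\langle\bF_d(h),\phi\rangle$ is
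\[I_d(h)=\int_{[\cU]}\Psi^{(t)}(uhg)\,\overline{\theta_\phi(uh)y(u)}\,du,\qquad t=4dN_J(B).\]
We claim that $\sum_dI_d$ converges to a one-sided cusp form. Its weight $k$ component then lies in $\mathcal N$ and satisfies the relation, which proves the proposition.

The pieces of $\Lie\cU$ for the bigrading $(\kappa,p_2)$ are
\[(1,-1);\qquad(2,-1);\qquad(1,0);\qquad(2,0),(0,1);\qquad(1,1),(3,0),(2,1),(0,2).\]
On these five groups of pieces, $2p-\delta^\vee=\kappa+2p_2$ equals $-1$, $0$, $1$, $2$, and at least $3$. Let $U''$ and $U'$ be the exponentials of the first and second pieces, and put $\cU^+=\cU\cap\widetilde N_1$. The last group of pieces is all of $\Lie\widetilde N_3$.

Let $\theta'$ be the constant term of $\theta_\phi$ along the piece $(1,1)$. This piece is dual to $(1,-1)$ under the symplectic form defined by $B$. So $\theta_\phi=\sum_{\gamma\in U''(\Q)}\theta'(\gamma\,\cdot)$; this is the mixed model of $\omega$. The function $\theta'$ is left invariant under $\SL_2^\delta(\Q)$ and $(U'\cU^+)(\Q)$, and is a Schwartz function along $U''(\A)$. It transforms under $(\cU\cap\widetilde N_2)(\A)$ by the character $\psi_B$, extended trivially to $N_B$.

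Let $\chi$ be a character of $\widetilde N_2/\widetilde N_3$ extending $\psi_By$. Since $B$ has an open orbit under $M_Q$, the group $U'(\Q)$ acts simply transitively on such extensions. Let $\cJ_\chi^{(t)}$ be the part of the series $\cJ_\chi$ where $q(w(X))=t$. By Lemma \ref{lem:PsiZ}, the $\psi_By$-coefficient of $\Psi^{(t)}$ along $\cU\cap\widetilde N_2$ is $\sum_{\gamma\in U'(\Q)}\cJ_\chi^{(t)}(\gamma\,\cdot)$. Unfolding first $\theta_\phi$ and then this sum gives
\[I_d(h)=\int_{\cU^+(\Q)\backslash\cU(\A)}\cJ_\chi^{(t)}(uhg)\,\overline{\theta'(uh)y(u)}\,du.\]

The noncompact directions of this integral are $U'(\A)$ and $U''(\A)$. By Lemma \ref{lem:jacobi}, $\sum_t|\cJ_\chi^{(t)}|$ has uniform moderate growth. As $U'$ acts freely on $\chi$, integration by parts shows that this sum decreases rapidly along $U'(\R)$, and it has compact support along $U'(\A_f)$. The factor $\theta'$ controls the direction $U''(\A)$.

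We may therefore sum over $d$ under the integral sign. So $\sum_dI_d$ is the same integral with $\cJ_\chi$ in place of $\cJ_\chi^{(t)}$, and it is smooth of uniform moderate growth. It is left invariant under $\SL_2^\delta(\Q)$, because $\cJ_\chi$ and $\theta'$ are. Its Fourier coefficients are the $I_d$. So it is cuspidal, hence rapidly decreasing, and one-sided.
\end{proof}

\section{The converse theorem}
In this section we prove Theorem \ref{thm:conv}. The function $\Psi_2$ below is the analogue of the series used in \cite[Section 9]{PolAC}, but our proof of its automorphy is different.

Let $\alpha$ be the simple root defining $P_1$, and let $\alpha',\alpha''$ be the next two simple roots along the Dynkin diagram. Thus $(\alpha,\alpha',\alpha'')$ is $(\alpha_1,\alpha_3,\alpha_4)$ for $E_7$ and $(\alpha_8,\alpha_7,\alpha_6)$ for $E_8$. From now on we take $\delta=\alpha$. Put
\[Z_2=U_\beta U_{\beta-\alpha},\qquad Z_3=Z_2U_{\beta-\alpha-\alpha'}.\]
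The normalizers of $Z_2$ and $Z_3$ are the maximal parabolic subgroups attached to $\alpha'$ and $\alpha''$. The group $\SL_3$ generated by $\alpha$ and $\alpha'$ acts on $Z_3$ by a three-dimensional representation.

\begin{proof}[Proof of Theorem \ref{thm:conv}]
By the hypothesis and Lemma \ref{lem:basic}, $\Phi=\sum_w\varphi_w$ converges absolutely. It is left invariant under $P_1(\Q)U_\beta(\A)$.

Its constant term along $Z_2$ is $\sum_BF_B$, where $F_B=\sum_{C,d}\varphi_{(0,B,C,d)}$. Each $F_B$ is invariant under $\SL_2^\alpha(\Q)$. For $N_J(B)=0$ this follows from Proposition \ref{prop:deg}, since $F_B=\sum_\xi F_{B,\xi}$. For $N_J(B)\neq0$, Proposition \ref{prop:nondeg} shows that every weight component of every theta coefficient of $F_B$ is automorphic. The $\theta_\phi$ are dense in $L^2([N_Q],\psi_B)$, so $F_B$ is invariant.

For a rational conjugate $L=\gamma^{-1}U_\beta\gamma$, define $\Phi^L(g)=\Phi(\gamma g)$. This is well defined, because $P_1$ is the normalizer of $U_\beta$. Every rational line in $Z_3$ is such a conjugate, and any two distinct lines are simultaneously conjugate to $(U_\beta,U_{\beta-\alpha})$. So the invariance just proved says that
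\begin{equation}\label{eq:glue}
(\Phi^L)_{L'}=(\Phi^{L'})_L\qquad\text{for all lines }L,L'\subseteq Z_3.
\end{equation}

Let $i\in\{2,3\}$. Every character $\chi$ of $[Z_i]$ is trivial on some line $L\subseteq Z_i$. By \eqref{eq:glue}, the coefficient $(\Phi^L)_\chi$ does not depend on the choice of $L$. Define
\[\Psi_i=\sum_\chi(\Phi^L)_\chi.\]
We can take $L=\gamma^{-1}U_\beta\gamma$ with $\gamma\in\SL_3(\Z)$ polynomially bounded in $\chi$. So the series converges absolutely, by integration by parts. By construction $\Psi_i$ is invariant under the rational points of the normalizer of $Z_i$, and $(\Psi_i)_L=\Phi^L$ for every line $L\subseteq Z_i$.

In particular $\Psi_2$ and $\Psi_3$ have the same constant term along every line of $Z_2$. So they have the same Fourier coefficients along $Z_2$, and they are equal. Their common value $\Psi$ is invariant under the rational points of two distinct standard maximal parabolic subgroups, hence under $G(\Q)$.

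We have $\Psi_w=\varphi_w$, and so $\Psi_X=A_X$ by Lemma \ref{lem:PsiZ}. Finally, $\nu$ is nontrivial on every nontrivial dominant cocharacter, so a $w$ fixed by such a cocharacter has $q(w)=0$. By Lemma \ref{lem:elem}(2), $\Psi$ is cuspidal.
\end{proof}

\section{Reduction theory}
In this section we choose good coordinates at a point where $\varphi_w$ is large. From now on, implied constants and exponents $C$ may depend on $G$, $\ell$ and the level, but not on $w$ or $D$. Write $a(y)=\alpha^\vee(y^{1/2})$.

\begin{proposition}\label{prop:red}
Suppose $\|\varphi_w\|\neq0$ and $D=-q(w)\geq2$. After replacing $w$ by an $M_1(\Z)$-translate, we have $w=(0,B,*,*)$, and there are $k_f\in K_f$ and $m\in M_1(\R)$ such that
\[w\cdot m=w_0,\qquad|\varphi_w(v_0)(mk_f)|\geq\tfrac12\|\varphi_w\|,\qquad\|m\|\leq D^C.\]
Moreover $m=u\,a(y)m'k_\infty$, where $u\in N_Q(\R)$, $k_\infty\in K$ and $m'\in\kappa(r)M_J^1(\R)$, with $B'=B\cdot m'$ bounded and
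\[r^6\gg D^{-7/8}.\]
\end{proposition}
\begin{proof}
Choose $m$ and $k_f$ with the first two properties. Then $|\nu(m)|=D^{-1/2}$. Translating by $M_1(\Z)$, we may assume that $m$ lies in a fixed Siegel set, with torus part $b$. By the \emph{length} of $Y\in\g(\R)$ we mean $\|\Ad(m)^{-1}Y\|$.

\emph{Step 1: $m$ is polynomially bounded.} Suppose that $\gamma(b)>C_0D$ for a simple root $\gamma$ of $M_1$, where $C_0$ is large. Let $P_\gamma\subseteq M_1$ be the corresponding maximal parabolic, with radical $N_\gamma$. By (F3), $j_w$ lies in a fixed lattice and has length $\ll D^{1/2}$. Lattice vectors outside $\Lie P_\gamma$ have length $\gg\gamma(b)$. So $j_w\in\Lie P_\gamma$.

Since $j_w$ is semisimple and generates an anisotropic torus, $V=H_w\cap N_\gamma$ is the radical of a proper rational parabolic subgroup of $H_w$. The operator $q(w)-(\ad j_w)^2$ maps $\Lie N_\gamma$ onto $\Lie V$ and preserves the central filtration of $\Lie N_\gamma$. Apply it to a fixed multiple of the root vectors. From the resulting vectors we can choose a basis $Y_i$ of $\Lie V$, adapted to this filtration, with $\exp Y_i\in K_f(n)$ and with lengths $\ll D/\gamma(b)<C_0^{-1}$.

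Hence $[V]/(V(\A_f)\cap K_f(n))$ is covered by the real points $x=\prod\exp(t_iY_i)$ with $0\leq t_i\leq1$, and each $m^{-1}xm$ is within $O(C_0^{-1})$ of the identity. By cuspidality and \eqref{eq:S0},
\[|\varphi_w(v_0)(mk_f)|\leq\|\varphi_w\|\sup_x\cS_0(v_0-\pi(m^{-1}xm)v_0).\]
For large $C_0$ this contradicts the choice of $m$. So $\gamma(b)\ll D$ for every simple root of $M_1$, and $\|m\|\leq D^C$.

\emph{Step 2: Siegel's lemma.} Let $\mathcal L\subseteq W$ be the lattice spanned by $e_{\beta-\alpha}$, $e_{\beta-\alpha-\alpha'}$ and $e_{\beta-\alpha-\alpha'-\alpha''}$. Its span is stable under the Borel subgroup of $M_1$, so the determinant of this span is a dominant weight. The central part of $m$ multiplies lengths in $W$ by $D^{1/4}$. Hence $\mathcal L$ has covolume $\ll D^{3/4}$.

The linear form $w$ has bounded norm for our length, and it takes values in $n^{-1}\Z$ on $\mathcal L$. So its kernel is either all of $\mathcal L$, or a rank two lattice of covolume $\ll D^{3/4}$. In either case the kernel contains a primitive vector of length $\ll D^{3/8}$.

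The group $\SL_3(\Z)$ attached to $\alpha'$ and $\alpha''$ is transitive on the primitive vectors of $\mathcal L$. After translating by a polynomially bounded element, we may assume that this vector is $e_{\beta-\alpha}$. Then $w=(0,B,*,*)$. Write $m$ as in the statement, by the Iwasawa decomposition of $M_1(\R)$. We have
\[y^{1/2}r^3=|\nu(m)|=D^{-1/2},\qquad y^{1/2}r^{-3}=\|\Ad(m)^{-1}e_{\beta-\alpha}\|\ll D^{3/8}.\]
Dividing gives $r^6\gg D^{-7/8}$. Finally $B'$ is a component of $w_0\cdot k_\infty^{-1}$, so it is bounded.
\end{proof}

\section{Quantitative Sturm bound}
We need a version of the $\SL_2$ Sturm bound of \cite{PolAC} that is uniform in the weight. Working with $L^2$-norms also makes it independent of the level. For a form $f$ on $\Mp_2(\A)$, put
\[|f_d|(y)^2=\int_{\SL_2(\widehat\Z)}|f_d(a(y)u)|^2\,du.\]

\begin{proposition}[Quantitative Sturm bound]\label{prop:sturm}
There is an absolute constant $C_1$ with the following property. If $f$ is a one-sided cusp form of weight $k$, then for all $d_0$ and all $y_0>0$,
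\[|f_{d_0}|(y_0)^2\leq C_1(1+y_0)(1+|k|)^2\sum_d\int_{\sqrt3/2\,\leq\,y\,\leq\,C_1(1+|k|)/|d|}|f_d|(y)^2\,\frac{dy}{y^2}.\]
\end{proposition}
\begin{proof}
The region $0\leq x\leq1$, $y\geq y_0$ covers the modular curve $O(1+y_0^{-1})$ times, and at least once if $y_0=\sqrt3/2$. By Parseval's identity,
\[\|f\|_{L^2}^2\asymp\sum_d\int_{\sqrt3/2}^\infty|f_d|(y)^2\,\frac{dy}{y^2}.\]
Right differentiation by $e_\alpha$ multiplies $f_d(a(y)u)$ by $2\pi i\,dy$, and produces a form with at most three weights. So by Lemma \ref{lem:onesided}, the part of the right side where $|d|y>R$ is $\ll R^{-2}(1+|k|)^2\|f\|_{L^2}^2$. If $R$ is a large enough multiple of $1+|k|$, this part can be absorbed into the left side. Hence $\|f\|_{L^2}^2$ is bounded by a constant times the sum in the statement.

The covering bound also gives $\int_{y_0}^{2y_0}|f_{d_0}|(y)^2\,dy/y\ll(1+y_0)\|f\|_{L^2}^2$. By Lemma \ref{lem:onesided}, the same holds for the derivative $y\,\partial_y$, with an extra factor $(1+|k|)^2$. The one-variable Sobolev inequality finishes the proof.
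\end{proof}

\section{Automatic convergence}
In this section we prove Theorem \ref{thm:auto}. It follows from the next proposition.

\begin{proposition}\label{prop:step}
There are constants $C$ and $D_0$ such that, if $D=-q(w)\geq D_0$ and $\|\varphi_w\|=\cM(D)$, then $\cM(D)\leq D^C\cM(D^{19/20})$.
\end{proposition}
\begin{proof}
We may assume $\cM(D)\neq0$. Put $w$ in the position of Proposition \ref{prop:red}, and keep its notation. Let $v=\pi(k_\infty)v_0$, which lies in a fixed compact subset of $\pi$. Set $E=D^{1/40}$. We will show that for every $j$,
\begin{equation}\label{eq:goal}
\cM(D)\leq D^C\cM(CE^2D^{7/8})+C_jD^CE^{-j}\cM(D),
\end{equation}
where $C$ does not depend on $j$. Taking first $j$ and then $D_0$ large gives the proposition, because $E^2D^{7/8}=D^{37/40}$.

\emph{Case 1: $N_J(B)=0$.} The function $\varphi_w$ is a Fourier coefficient of some $F_{B,c}$ along $N_1$. So $|F_{B,c}(v)(g)|\geq\frac12\cM(D)$ at a point $g=u'hm'k_f'$, where $u'\in N_Q(\R)$ and $h\in\SL_2^\alpha(\R)$ have norm at most $D^C$, and $k_f'\in K_f$.

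Expand $F_{B,c}(v)(g)=\sum F_{B,\xi}(v)(g)$ over $\xi=(c,*)$. Let $|\xi|$ be the norm of the linear form $\xi\cdot hm'$ on the subspace $\Ad(m')^{-1}(\rr\otimes\R^2)$ of $\g(\R)$. The contributing $\xi$ lie in the dual of $n(\rr\cap J(\Z))\otimes\Z^2$. Since $B$ and $g$ are polynomially bounded, at most $(DT)^C$ of them have $|\xi|\leq T$, for $T\geq1$. Integration by parts and \eqref{eq:basic} give
\[|F_{B,\xi}(v)(g)|\ll_j|\xi|^{-j}D^C\cM(D).\]
So the terms with $|\xi|>E$ are accounted for by the second term of \eqref{eq:goal}.

Now suppose $|\xi|\leq E$. Write $h=\gamma h_1$, where $\gamma\in\SL_2(\Z)$ and $y_1=\mathrm{Im}(h_1\cdot i)\geq\sqrt3/2$. Put $\xi\cdot\gamma=(c_1,c_1')$. By Proposition \ref{prop:deg} and \eqref{eq:basic},
\[|F_{B,\xi}(v)(g)|=|F_{B,\xi\cdot\gamma}(v)(\gamma^{-1}g)|\leq D^C\cM(|q(B,c_1)|).\]
The linear form $c_1\cdot a(y_1)m'$ has norm $\ll E$, and we extend it to $J\otimes v_1$ with the same norm. The quartic form has bidegree $(2,2)$ in the two middle coordinates when the outer ones vanish, and $B'$ is bounded. Therefore
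\[y_1r^6|q(B,c_1)|=|q(B',c_1\cdot a(y_1)m')|\ll E^2.\]
So $|q(B,c_1)|\ll E^2D^{7/8}$. Summing over these $\xi$ gives the first term of \eqref{eq:goal}.

\emph{Case 2: $N_J(B)\neq0$.} Since $B$ lies in a fixed lattice and $B'$ is bounded, the number $\epsilon=|N_J(B')|=r^6|N_J(B)|$ satisfies $D^{-7/8}\ll\epsilon\ll1$.

Let $d_0=q(w)/4N_J(B)$, and form the functions $\bF_d$ with $g=m'k_f$. The function $\varphi_w$ is a Fourier coefficient of $F_{B,d_0}$ along $N_1\cap N_Q$. The Sobolev inequality on a fixed compact quotient of $N_Q(\R)$ gives
\begin{equation}\label{eq:sob}
\cM(D)\leq D^C\|\bF_{d_0}(v';a(y),g)\|
\end{equation}
for some $v'$ in a fixed compact subset of $\pi$. We split the right side into weights, at $k_0=E/\epsilon\leq D^C$.

First consider $|k|>k_0$. Let $\Theta$ be the generator of $\SO(2)$. The operator $d\omega(\Theta)$ is also given by a quadratic element $\Theta_B$ of the enveloping algebra of $N_Q$, whose coefficients are the entries of the inverse of $x\mapsto B\times x$. For $s\in\Mp_2(\R)$ and $x\in N_Q(\R)$, the definition of $\bF_d$ gives
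\[\bF_d(v';hs,g)=\omega(s)^{-1}\bF_d(\pi(s)v';h,g),\qquad\bF_d(\pi(x)v';h,g)=\omega(m'xm'^{-1})\bF_d(v';h,g).\]
So differentiating $\bF_d$ in $h$ by $\Theta$ has the same effect as applying $\Theta-\Ad(m')^{-1}\Theta_B=\Theta-\Theta_{B'}$ to $v'$. The inverse of $x\mapsto B'\times x$ is $N_J(B')^{-1}$ times a quadratic polynomial in $B'$. Hence $\Theta-\Theta_{B'}$ has coefficients $O(\epsilon^{-1})$. Differentiating $j$ times and using \eqref{eq:basic}, we get
\[\|\bF_{d_0,k}(a(y))\|\ll_j(|k|\epsilon)^{-j}D^C\cM(D).\]
So the weights $|k|>k_0$ are accounted for by the second term of \eqref{eq:goal}.

Now let $|k|\leq k_0$. By Proposition \ref{prop:nondeg}, we may apply Proposition \ref{prop:sturm} to the coefficients $\langle\bF_{d,k},\phi\rangle$. Sum the result over an orthonormal basis of Schwartz functions $\phi$. Because $\omega$ is unitary, $\|\bF_{d,k}\|$ is right invariant under the level $n$ subgroup of $\SL_2(\widehat\Z)$. We obtain
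\[\|\bF_{d_0,k}(a(y))\|^2\leq D^C\sum_d\int\!\!\int\|\bF_{d,k}(a(y')u)\|^2\,du\,\frac{dy'}{y'^2},\]
where $y'\geq\sqrt3/2$, $|d|y'\ll k_0$ and $u\in\SL_2(\widehat\Z)$. For the $d$ that contribute, $4dN_J(B)$ is a nonzero value of $q$ on a fixed lattice. So there are at most $D^C$ of them, and $y'\leq D^C$. Moreover
\[|4dN_J(B)|\ll k_0|N_J(B)|=Er^{-6}\ll ED^{7/8}.\]
By \eqref{eq:basic}, it follows that $\|\bF_{d_0,k}(a(y))\|\leq D^C\cM(CED^{7/8})$. Summing over $|k|\leq k_0$ and using \eqref{eq:sob} gives \eqref{eq:goal}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:auto}]
Let $D\geq D_0$, and choose $w$ that attains the maximum $\cM(D)$. Either $|q(w)|<D_0$, or Proposition \ref{prop:step} applies to $w$. As $\cM$ is increasing, in both cases
\[\cM(D)\leq\max\{\cM(D_0),\,D^C\cM(D^{19/20})\}.\]
Iterating this inequality gives $\cM(D)\leq D^{20C}\cM(D_0)$.
\end{proof}

\end{document}
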